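\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathbf M}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\CT}{\mathscr C_{\mathrm T}}
\newcommand{\bT}{\partial_{\mathrm T}}
\newcommand{\di}{\partial_\infty}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\newcommand{\on}{\mathbin{\llcorner}}
\newcommand{\sm}{\setminus}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\QI}{\operatorname{QI}}
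\newcommand{\spt}{\operatorname{spt}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title[Quasi-isometric rigidity of products]{Quasi-isometric rigidity of
products in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A proper $\CAT(0)$ space with a minimal geometric group action splits
isometrically as soon as it is quasi-isometric to a product of two unbounded
metric spaces. Every quasi-isometry between two spaces with such actions
preserves the de Rham decomposition, up to a uniformly bounded error.
For Hadamard manifolds the second statement is a theorem of Kapovich, Kleiner,
and Leeb, which depends on rank rigidity. We prove both statements for all
$\CAT(0)$ groups, with no assumption on the irreducible factors and without
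geodesic completeness. The proof combines the top-dimensional Tits cycles of
Kleiner and Lang with a new splitting theorem for coarsely invariant product
structures.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

\subsection{Overview}
Taking products is the simplest way to build nonpositively curved spaces of
higher rank, and one would like to know whether a product can be recognized
from its large-scale geometry. For symmetric spaces and Euclidean buildings
this is part of the quasi-isometric rigidity theorems in~\cite{EskF,KleL}.
Kapovich, Kleiner, and Leeb~\cite{KapKL} then showed that quasi-isometries
between universal covers of closed nonpositively curved manifolds preserve the
de Rham decomposition. Their argument has to know what the irreducible factors
look like: the asymptotic cones of each factor must either have many cut points
or be buildings. For manifolds, this is supplied by the rank rigidity
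theorem~\cite{Bal,BurS}. For $\CAT(0)$ spaces the corresponding dichotomy is a
conjecture of Ballmann and Buyalo~\cite{BalB}. It has been confirmed in special
situations, for instance for cube complexes~\cite{CapS} and for geodesically
complete spaces without $3$-flats~\cite{Sta1}; see also~\cite{Sta2,Sta3}.

The visual boundary does not help, because it is not preserved by
quasi-isometries~\cite{CroK}. Kleiner and Lang~\cite{KL} found a part of the
boundary that is preserved in complete generality: the top-dimensional cycles
in the Tits boundary, together with the pattern in which their supports
intersect. (For $2$-complexes see also~\cite{BesKS,Xie}.) In a symmetric space
this pattern encodes the Tits building, and this leads to the known rigidity
theorem.

In this paper we use the same invariant to obtain a rigidity theorem for all
$\CAT(0)$ groups. We show that every coarse product decomposition forces an
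isometric one, whatever the coarse factors are, and that the de Rham
decomposition is invariant under quasi-isometries. We do not prove the rank
rigidity conjecture. The point is that its expected consequences for products
can be established without it, and also for spaces that are not geodesically
complete.

\subsection{Setup}
A group of isometries of a $\CAT(0)$ space $X$ acts \emph{minimally} if it
preserves no non-empty closed convex proper subset.

\begin{definition}[admissible space]
A proper unbounded $\CAT(0)$ space $X$ is \emph{admissible} if $\Isom(X)$ acts
cocompactly, minimally, and without a fixed point in $\di X$.
\end{definition}

If an infinite group acts geometrically (properly discontinuously and
cocompactly) on a proper $\CAT(0)$ space, then it preserves an admissible
closed convex subset, on which it still acts geometrically. If the space is
geodesically complete, this subset is the whole space. See
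Section~\ref{subsect:adm}. Thus our results apply to every infinite $\CAT(0)$
group.

A space is \emph{reducible} if it is isometric to a product of two spaces with
more than one point each. By~\cite{CapM,FoeL}, an admissible space has a
canonical \emph{de Rham decomposition}
\[
X = \R^m \times X_1 \times \dots \times X_k \qquad (m,k \ge 0)
\]
in which the $X_i$ are irreducible and different from $\R$. We say that $X$ has
\emph{no Euclidean factor} if $m = 0$. For $I \subset \{1,\dots,k\}$ we write
$X_I := \prod_{i \in I} X_i$. Two maps are \emph{$D$-close} if their distance
is at most $D$ at every point.

\subsection{Coarse products and the de Rham decomposition}
In the first result, nothing is assumed about the factors $Y_1,Y_2$.

\begin{theorem}[coarse products] \label{thm:products}
An admissible space $X$ is quasi-isometric to a product of two unbounded metric
spaces if and only if $X$ is reducible.

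If $X$ has no Euclidean factor and $f \colon X \to Y_1 \times Y_2$ is an
$(L,a)$-quasi-isometry to a product of metric spaces, then there is a partition
$\{1,\dots,k\} = I \sqcup J$ such that $f$ is $D$-close to a product of
quasi-isometries $X_I \to Y_1$ and $X_J \to Y_2$, where $D = D(X,L,a)$.
\end{theorem}

We deduce this from the following theorem, applied to $X \times X$.

\begin{theorem}[de Rham decomposition] \label{thm:derham}
Let $X = \R^m \times \prod_{i=1}^k X_i$ and
$X' = \R^{m'} \times \prod_{j=1}^{l} X'_j$ be admissible spaces with their
de Rham decompositions, and let $f \colon X \to X'$ be an
$(L,a)$-quasi-isometry. Then $m = m'$ and $k = l$. After renumbering the
factors, there are quasi-isometries $f_i \colon X_i \to X'_i$ such that
$\pr'_i \circ f$ is $D$-close to $f_i \circ \pr_i$ for all $i$, where
$\pr_i,\pr'_i$ are the projections and $D = D(X,X',L,a)$.
\end{theorem}

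In particular, if $X$ has no Euclidean factor, then $\prod_i \QI(X_i)$ has
finite index in the quasi-isometry group $\QI(X)$. For groups we get the
following.

\begin{corollary}[$\CAT(0)$ groups] \label{cor:groups}
The dimension of the Euclidean factor, the number of irreducible factors, and
the quasi-isometry types of these factors are quasi-isometry invariants of
infinite $\CAT(0)$ groups. If a $\CAT(0)$ group is quasi-isometric to a direct
product of two infinite finitely generated groups, then it has a subgroup of
finite index which, modulo a finite normal subgroup, is a cocompact lattice in
$\Isom(Z_1) \times \Isom(Z_2)$ for two unbounded proper $\CAT(0)$ spaces
$Z_1,Z_2$.
\end{corollary}

\begin{remark}
Cocompactness cannot be dropped from Theorem~\ref{thm:products}. The Euclidean
cone over the graph $K_{3,3}$ with edges of length greater than $\pi/2$ is
irreducible and bi-Lipschitz equivalent to a product of two trees. Nor can one
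allow fixed points at infinity. Let $\alpha,\beta \in \R^2$ be linearly
independent with $\langle\alpha,\beta\rangle > 0$, and consider the metric
\[
|dt|^2 + e^{2\langle\alpha,t\rangle}dx^2 + e^{2\langle\beta,t\rangle}dy^2
\]
on $\R^2 \times \R \times \R$. It is homogeneous and bi-Lipschitz equivalent to
the product of two hyperbolic planes. Its curvature operator is nonpositive,
with image spanned by $\alpha \wedge \partial_x$, $\beta \wedge \partial_y$,
and $\partial_x \wedge \partial_y$, so its holonomy is irreducible.
\end{remark}

\subsection{Factorizations at infinity}
The proof of Theorem~\ref{thm:derham} has two independent parts. The first part
concerns the quasi-isometries of a given product.

\begin{theorem}[virtual invariance] \label{thm:virtual}
Let $X = Y_1 \times Y_2$ be a product of two admissible spaces without Euclidean
factor. Then $\QI(X)$ has a subgroup of finite index such that every
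$(L,a)$-quasi-isometry representing one of its elements is $D$-close to a
product of quasi-isometries of $Y_1$ and $Y_2$, where $D = D(Y_1,Y_2,L,a)$.
\end{theorem}

The supports of the top-dimensional cycles define a preorder on a subset of the
Tits cone, which we call the core. Quasi-isometries preserve this preorder
by~\cite{KL}, and by the K\"unneth formula a product decomposition of $X$
factorizes it. Any two factorizations have a common refinement, as in the
classical theory of ordered sets~\cite{Has}. For reasons of dimension there are
thus only finitely many (Section~\ref{sect:core}). A quasi-isometry that fixes
the given factorization is then shown to be close to a product map, by means of
the higher rank Morse Lemma (Section~\ref{sect:bounded}). As in~\cite{KapKL},
the factors are located through intersections of maximal flats. However, we
never have to decide whether the core of an irreducible space can be factorized.

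\subsection{A splitting theorem}
Suppose that $X$ is quasi-isometric to a product as in
Theorem~\ref{thm:virtual}. Then a subgroup of finite index in $\Isom(X)$
coarsely preserves the two families of fibers. The second part of the proof
turns this information into an isometric splitting.

\begin{theorem}[splitting] \label{thm:splitting}
Let $X$ be a proper $\CAT(0)$ space, and let $H$ be a group of isometries that
acts cocompactly, minimally, and without a fixed point in $\di X$. Suppose that
$(f_1,f_2) \colon X \to Y_1 \times Y_2$ is a quasi-isometry to a product of two
unbounded metric spaces, and that for some constants $L,a$,
\begin{equation} \label{eq:fibers}
d(f_s(hx),f_s(hy)) \le L\,d(f_s(x),f_s(y)) + a
\end{equation}
for all $h \in H$, $x,y \in X$, and $s = 1,2$. Then $X$ is reducible.
\end{theorem}

The closest earlier results are Monod's splitting and superrigidity theorems
for products of locally compact groups and their lattices~\cite{Mon}. Here
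there is no ambient product group. Instead, we take a path in $Y_2$ that is
stretched as much as possible in $X$, and we show that most of its copies over
a large ball in $Y_1$ are almost parallel geodesics. Counting points in such
balls, in the spirit of Patterson's construction~\cite{Pat}, we find a whole
$H$-orbit at infinity along which a sum of two Busemann functions does not
increase. We finish with a splitting criterion from~\cite{CapM};
compare also~\cite{Ric}.


\section{Preliminaries}

\subsection{Metric notions}
We write $B_p(r)$ for closed balls and $N_r(A)$ for closed neighborhoods.
Products carry the $l_2$ metric. An \emph{$(L,a)$-quasi-isometry} is a map $f$
with $a$-dense image and
\[
L^{-1}d(x,y) - a \le d(f(x),f(y)) \le L\,d(x,y) + a.
\]
We denote by $\bar f$ a quasi-inverse, with constants depending only on $L,a$.
The group $\QI(X)$ consists of the quasi-isometries $X \to X$ modulo bounded
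distance.

For a proper $\CAT(0)$ space $X$, we denote by $\di X$ the visual boundary, by
$\bT X$ the Tits boundary, and by $\CT X$ the Tits cone, with vertex $o$. For
$p \in X$, the $1$-Lipschitz map $\can_p \colon \CT X \to X$ sends the rays from
$o$ isometrically to the corresponding rays from $p$. For a product,
$\CT(X_1 \times X_2) = \CT X_1 \times \CT X_2$. Our general reference
is~\cite{BriH}.

\subsection{Admissible spaces} \label{subsect:adm}
Suppose that an infinite group $\Gamma$ acts geometrically on a proper $\CAT(0)$
space. By cocompactness there is a minimal non-empty closed convex invariant
subset $X$. It is the whole space if the latter is geodesically complete
\cite[II.6.20]{BriH}. We recall why $X$ is admissible (compare~\cite{AdaB}).
Suppose that $\Isom(X)$ fixes $\xi \in \di X$. Choose $\gamma_i \in \Gamma$ and
$p \in X$ such that $\gamma_ip \to \xi$ within bounded distance of a ray.
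Each generator of $\Gamma$ has bounded displacement along this ray. After
passing to a subsequence, its conjugates by the $\gamma_i$ therefore all agree,
so that $\gamma_i\gamma_1^{-1}$ is central. By minimality, this element has
constant displacement and is thus a translation of the Euclidean factor
\cite[II.6.15]{BriH}. Hence $\xi$ belongs to the boundary of that factor and is
moved by a reflection, a contradiction.

Let now $X$ be admissible. We use the following known facts.

\begin{itemize}
\item[(A1)] The maximal dimension $n \ge 1$ of a flat in $X$, called the
\emph{rank}, equals the asymptotic rank of~\cite{KL} and is a quasi-isometry
invariant. It is additive for products. The cone $\CT X$ contains no embedded
$(n+1)$-cube, and $H_j(U,V) = 0$ for $j > n$ and all open sets
$V \subset U \subset \CT X$. See \cite[Theorems A and C]{Kle}; only
cocompactness is needed here.
\item[(A2)] Every isometry of $X$ preserves the de Rham decomposition, up to a
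permutation of isometric factors \cite[Theorem 1.9]{CapM}.
\item[(A3)] If $X \ne \R$ is irreducible, then every non-trivial normal subgroup
of $\Isom(X)$ acts minimally and without a fixed point in $\di X$
\cite[Theorem 1.10]{CapM}.
\end{itemize}

Products of admissible spaces are admissible. Conversely, so is every de Rham
factor $X_i$ of $X$. Indeed, a closed convex set in $X_i$ or a point in
$\di X_i$ that is invariant under $\Isom(X_i)$ can be copied to all factors
isometric to $X_i$. By~(A2) this gives an invariant convex set in $X$, or a
finite invariant set of orthogonal points in $\bT X$, whose barycenter is fixed.
A bounded factor is excluded in the same way, by using its circumcenter.

\begin{lemma}[isolating flats] \label{lem:isolate}
Let $X$ be admissible, of rank $n$, and without Euclidean factor. There are a
constant $R_0$ and a function $\varrho$ such that for every $z \in X$ there are
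finitely many $n$-flats $F^j$ that meet $B_z(R_0)$ and satisfy
\[
\bigcap_j N_R(F^j) \subset B_z(\varrho(R)) \quad \text{for all $R \ge 0$.}
\]
The boundaries of these flats have no common point.
\end{lemma}

\begin{proof}
The intersection $\Delta$ of the boundaries of all $n$-flats is an invariant
closed convex subset of a round sphere. If $\Delta$ contains antipodal points,
then these form an invariant subsphere bounding a flat. The parallel set of this
flat is invariant and hence equals $X$, which is excluded. If $\Delta$ is
non-empty and has no antipodal points, then its circumcenter is fixed, which is
also excluded. So $\Delta = \emptyset$, and by compactness the boundaries of
finitely many $n$-flats $F^j$ have no common point. The closed convex set
$\bigcap_j N_R(F^j)$ then contains no ray and is bounded. Now use cocompactness.
\end{proof}

\begin{lemma}[invariant boundaries] \label{lem:invariant}
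Let $X$ and $H$ be as in the first sentence of Theorem~\ref{thm:splitting},
with $X$ irreducible. If $Y \subset X$ is closed and convex and $\di Y$ is
non-empty and $H$-invariant, then $Y = X$.
\end{lemma}

\begin{proof}
The finite-dimensional $\CAT(1)$ space $\Delta := \bT Y$ has radius greater than
$\pi/2$, because otherwise $H$ would fix one of its points
\cite[Proposition 1.4]{BalL}. By \cite[Proposition 3.6]{CapM}, there are then
minimal sets among the closed convex sets with boundary $\Delta$. Moreover,
their union is closed and convex and splits as $Y_0 \times Y'$, the minimal sets
being the fibers $Y_0 \times \{y\}$. This union is $H$-invariant, so it equals
$X$. As $X$ is irreducible, $Y'$ is a point. Thus $X$ itself is one of the
minimal sets, and $Y = X$.
\end{proof}

\subsection{Cycles of top dimension} \label{subsect:cycles}
We now state what we need from~\cite{KL}, with the numbering of the arXiv
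version. Let $X$ be admissible of rank $n$. A \emph{cycle} is a locally integral
$n$-current $S$ with $\partial S = 0$. Its mass measure is $\|S\|$, and $\M$
denotes total mass. Put
\begin{align*}
\Theta_{p,r}(S) &:= r^{-n}\,\|S\|(B_p(r)), \\
F_{p,r}(S) &:= r^{-n-1}\inf\{\M(V) : \spt(S - \partial V) \cap B_p(r)
= \emptyset\},
\end{align*}
where $V$ runs through the integral $(n+1)$-currents with compact support. We
only consider cycles with $\limsup_{r\to\infty}\Theta_{p,r}(S) < \infty$. We
write $S \sim T$ if $F_{p,r}(S-T) \to 0$ as $r \to \infty$. The classes $[S]$
form a group $\cZ X$. If $g,g'$ are Lipschitz maps at bounded distance from each
other, and the distance of $g(x)$ from a base point grows linearly, then the
geodesic homotopy shows that $g_\#S \sim g'_\#S$.

We call $S$ \emph{$C$-controlled} if $\Theta_{p,r}(S) \le C$ for all $p \in X$
and $r > C$, and if $\M(S \on B_x(r)) \le C\,\M(T)$ for all $x \in \spt S$,
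almost all $r > C$, and all compactly supported integral currents $T$ with
$\partial T = \partial(S \on B_x(r))$. In the language of~\cite{KL}, $S$ is a
quasi-minimizer with controlled density. An oriented $n$-flat is area-minimizing
and controlled.

\begin{lemma}[Morse Lemma at a point] \label{lem:morse}
Let $S$ be $C$-controlled and $x \in \spt S$. If $T \sim S$ and
$\Theta_{x,r}(T) \le C$ for all $r > C$, then $d(x,\spt T) \le b = b(X,C)$.
\end{lemma}

\begin{proof}
By \cite[Lemma 3.4]{KL} there is $c = c(X,C) > 0$ with $F_{x,r}(S) \ge c$ for
$r > 4C$. By \cite[Proposition 4.5]{KL} there is $b = b(X,C) \ge 4C$ with
$F_{x,r}(S-T) < c$ for $r > b$. So $\spt T$ meets $B_x(r)$ for every $r > b$.
\end{proof}

\begin{itemize}
\item[(K1)] Every class in $\cZ X$ contains an area-minimizing cycle $M$. If for
every $p$ the class contains a cycle $S$ with $\Theta_{p,r}(S) \le C$ for all
$r > 0$, then every such $M$ is $C'$-controlled, with $C' = C'(X,C)$
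\cite[Theorem 5.6, Proposition 4.5]{KL}.
\end{itemize}

For the remaining statements let $n \ge 2$. Let $\bZ_n(\CT X)$ be the group of
locally integral $n$-cycles in $\CT X$ whose support is a proper metric space.

\begin{itemize}
\item[(K2)] The map $\Sigma \mapsto [\can_{p\#}\Sigma]$ is an isomorphism
$\bZ_n(\CT X) \to \cZ X$ independent of $p$, and
$\|\Sigma\|(B_o(1)) \le \limsup_{r\to\infty}\Theta_{p,r}(S)$ for every $S$ in
the class corresponding to $\Sigma$. Every $\Sigma \in \bZ_n(\CT X)$ is the cone
over a compactly supported integral $(n-1)$-cycle in $\bT X$, and all such
cycles occur. There is no non-zero compactly supported integral $n$-current in
$\bT X$. See \cite[Theorem 7.3, Remark 9.2, Theorems 9.3 and 9.4]{KL}.
\item[(K3)] An $(L,a)$-quasi-isometry $f \colon X \to X'$ between admissible
spaces induces an isomorphism $\cZ f \colon \cZ X \to \cZ X'$. If $S$ is
$C$-controlled, then $\cZ f\,[S]$ contains a $C'$-controlled cycle whose support
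is at Hausdorff distance at most $C'$ from $f(\spt S)$, where
$C' = C'(X,X',L,a,C)$
\cite[Lemma 3.5, Propositions 10.1 and 10.3, Theorem 10.6]{KL}.
\item[(K4)] Let $\Sigma' \in \bZ_n(\CT X')$ correspond to
$\Sigma \in \bZ_n(\CT X)$ under $\cZ f$. Then each of the sets
$f(\can_p(\spt\Sigma))$ and $\can_{f(p)}(\spt\Sigma')$ lies within distance
$o(r)$ of the other, at distance $r$ from $f(p)$ \cite[Proposition 11.1]{KL}.
\end{itemize}

Fix a non-principal ultrafilter $\omega$ on the positive integers. Let
$X_\omega$ be the ultralimit of $(X,i^{-1}d,p)$. We regard $\CT X$ as a subset of
$X_\omega$ through the isometric embedding $v \mapsto [(\can_p(iv))_i]$, which
does not depend on $p$. An $(L,a)$-quasi-isometry $f$ induces an
$L$-bi-Lipschitz homeomorphism $f_\omega \colon X_\omega \to X'_\omega$ with
$f_\omega(o) = o$. This construction is compatible with composition and does not
see bounded perturbations. As $\spt\Sigma$ is proper, it is the ultralimit of
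the set $\can_p(\spt\Sigma)$. So (K4) says that
\begin{equation} \label{eq:supports}
f_\omega(\spt\Sigma) = \spt\Sigma'.
\end{equation}


\section{The Euclidean factor}

We first remove the Euclidean factor from the discussion.

\begin{proposition}[descent] \label{prop:descent}
Let $X = \R^m \times X_0$ and $X' = \R^{m'} \times X'_0$ be admissible of rank
$n \ge 2$, where $X_0$ and $X'_0$ have no Euclidean factor and may be points.
Let $f \colon X \to X'$ be an $(L,a)$-quasi-isometry. Then $m = m'$, and there
is a quasi-isometry $f_0 \colon X_0 \to X'_0$ such that $\pr'_0 \circ f$ is
$D$-close to $f_0 \circ \pr_0$. The constant $D$ and the constants of $f_0$
depend only on $X,X',L,a$.
\end{proposition}

\begin{proof}
In this proof, all bounds depend only on $X,X',L,a$. Let $F \subset X$ be an
$n$-flat. By (K3), $f(F)$ is at bounded Hausdorff distance from the support of a
controlled cycle $S$. For every translation $\tau$ of the factor $\R^{m'}$, the
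cycle $\tau_\#S$ is controlled with the same constant, and $\tau_\#S \sim S$.
By Lemma~\ref{lem:morse}, $\tau(f(F))$ lies in a bounded neighborhood of $f(F)$.
The bound does not depend on $\tau$.

Let $x \in X$. Choose flats $F^j \subset X_0$ for the point $\pr_0(x)$ as in
Lemma~\ref{lem:isolate}; if $X_0$ is a point, take $X_0$ itself. Then $f(x)$ is
at bounded distance from $f(\R^m \times F^j)$ for each $j$, and hence so is
every point of the $\R^{m'}$-fiber through $f(x)$. Thus $\pr_0 \circ \bar f$
maps this fiber into a ball of bounded radius. The same holds with the roles of
$f$ and $\bar f$ exchanged.

Therefore $f$ and $\bar f$ induce coarsely Lipschitz maps between $X_0$ and
$X'_0$ which are quasi-inverse to each other. They also embed $\R^m$ and
$\R^{m'}$ quasi-isometrically into one another, so $m = m'$.
\end{proof}


\section{Factorizations of the core} \label{sect:core}

Let $X$ be admissible of rank $n \ge 1$, and put $C := \CT X$. Homology in this
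section is singular homology with rational coefficients. Let
\[
H(X) := H_n(C,C \sm \{o\}).
\]
For a closed ball $B$ around $o$, the map $H_n(C,C \sm B) \to H(X)$ is an
isomorphism. Hence a class $\alpha \in H(X)$ determines a local class
$\alpha_v \in H_n(C,C \sm \{v\})$ at every point $v \in C$. We put
$\spt\alpha := \{v : \alpha_v \ne 0\}$. By a \emph{support} we mean a set
$\spt\alpha$ with $\alpha \ne 0$. Every support contains $o$ and is invariant
under the dilations of $C$.

\begin{lemma}[supports] \label{lem:supports}
If $n \ge 2$, then the supports are exactly the sets $\spt\Sigma$ with
$0 \ne \Sigma \in \bZ_n(\CT X)$.
\end{lemma}

\begin{proof}
Put $Z := \bT X$ and identify $H(X)$ with $H_{n-1}(Z)$. If $v \ne o$ lies on the
ray through $z \in Z$, then $\alpha_v = 0$ if and only if $\alpha$ comes from
$H_{n-1}(Z \sm \{z\})$. Open subsets of $Z$ are locally Lipschitz contractible.
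By~\cite{Mit}, their integral singular homology is therefore naturally
isomorphic to the homology of integral currents with compact support. By~(K2),
in degree $n-1$ the latter is simply the group of cycles. So some positive
multiple of $\alpha$ corresponds to an integral $(n-1)$-cycle $R$ in $Z$, and
$\alpha_v = 0$ if and only if $z \notin \spt R$. Every $R$ arises in this way.
Now apply~(K2).
\end{proof}

\begin{definition}[core]
The \emph{core} $C(X) \subset \CT X$ is the union of all supports. For
$v,w \in C(X)$ we write $v \preceq w$ if every support containing $w$ also
contains $v$. We call $v,w$ \emph{equivalent} if $v \preceq w \preceq v$.
\end{definition}

The relation $\preceq$ is a preorder, $o \preceq v$ for all $v$, and $v$ is
equivalent to $tv$ for all $t > 0$. The cone over the boundary of an $n$-flat is
a support. If $X$ has no Euclidean factor, it thus follows from
Lemma~\ref{lem:isolate} that
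\begin{equation} \label{eq:least}
v \preceq o \quad \Longrightarrow \quad v = o.
\end{equation}
By Lemma~\ref{lem:supports} and~\eqref{eq:supports}, a quasi-isometry
$f \colon X \to X'$ in rank $n \ge 2$ induces a homeomorphism
$f_\omega \colon C(X) \to C(X')$ that maps supports to supports and is an
isomorphism of preordered sets. In particular, $\QI(X)$ acts on $C(X)$.

\begin{lemma}[core of a product] \label{lem:kunneth}
If $X = X_1 \times X_2$ with admissible factors, then
$C(X) = C(X_1) \times C(X_2)$, and $(v_1,v_2) \preceq (w_1,w_2)$ if and only if
$v_1 \preceq w_1$ and $v_2 \preceq w_2$.
\end{lemma}

\begin{proof}
Let $n_s$ be the rank of $X_s$, and put $C_s := \CT X_s$. By the K\"unneth
formula and~(A1),
\[
H_n(C,C \sm \{v\}) = H_{n_1}(C_1,C_1 \sm \{v_1\}) \otimes
H_{n_2}(C_2,C_2 \sm \{v_2\})
\]
for every $v = (v_1,v_2)$. So every $\gamma \in H(X)$ is a finite sum
$\sum_i \alpha^i \otimes \beta^i$ with $\alpha^i \in H(X_1)$ and
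$\beta^i \in H(X_2)$. By naturality, applied to a product of two large balls,
$\gamma_v = \sum_i \alpha^i_{v_1} \otimes \beta^i_{v_2}$. This has two
consequences. First, a product of supports is a support. Second, for each $v_2$,
\[
\{v_1 : (v_1,v_2) \in \spt\gamma\}
= \bigcup_\lambda \spt\Bigl( \sum_i \lambda(\beta^i_{v_2})\,\alpha^i \Bigr),
\]
where $\lambda$ runs through the linear functionals on
$H_{n_2}(C_2,C_2 \sm \{v_2\})$. Thus each slice of a support, in either
direction, is a union of supports.

The formula for the core follows. If $v_s \preceq w_s$ for $s = 1,2$, then a
support containing $(w_1,w_2)$ contains $(v_1,w_2)$ and then $(v_1,v_2)$. The
converse follows by testing with products of supports.
\end{proof}

For the rest of this section, all spaces are admissible and have no Euclidean
factor.

\begin{definition}[factorization]
A pair $(A,B)$ of subsets of $C(X)$ containing $o$ is a \emph{factorization} if
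there is a homeomorphism $A \times B \to C(X)$ which is an isomorphism of
preordered sets and satisfies $(a,o) \mapsto a$ and $(o,b) \mapsto b$.
\end{definition}

By Lemma~\ref{lem:kunneth}, a splitting $X = X_1 \times X_2$ gives the
factorization $(C(X_1) \times \{o\},\{o\} \times C(X_2))$. The group $\QI(X)$
permutes the factorizations.

\begin{proposition}[finiteness] \label{prop:finite}
If $X$ has rank $n$, then $C(X)$ has at most $2^n$ factorizations.
\end{proposition}

\begin{proof}
Call a subset $E \subset C(X)$ containing $o$ an \emph{ideal} if it has the
following two properties: $v \preceq w \in E$ implies $v \in E$, and every least
upper bound of two points of $E$ belongs to $E$. Intersections of ideals are
ideals. By~\eqref{eq:least}, both members of a factorization $(A,B)$ are ideals.
The point of $C(X)$ corresponding to $(a,b)$ is a least upper bound of $a$ and
$b$, so it lies in an ideal $E$ if and only if both $a$ and $b$ do. Hence the
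homeomorphism $A \times B \to C(X)$ restricts to a homeomorphism
\begin{equation} \label{eq:restrict}
(E \cap A) \times (E \cap B) \to E.
\end{equation}

Consider a finite list of factorizations. Applying~\eqref{eq:restrict}
repeatedly, we get a homeomorphism $E_1 \times \dots \times E_r \to C(X)$. Here
the $E_i$ are the intersections, other than $\{o\}$, obtained by choosing one
member from each factorization in the list. Each $E_i$ is an ideal and so
contains a ray. By~(A1), $r \le n$.

Choose a list for which $r$ is maximal, and let $(A,B)$ be any factorization.
By maximality, one of $E_i \cap A$ and $E_i \cap B$ equals $\{o\}$. So
by~\eqref{eq:restrict} each $E_i$ is contained in exactly one of $A$ and $B$,
and it meets the other only in $o$. Applying~\eqref{eq:restrict} for the
factorizations in the list to the ideals $A$ and $B$, we see that these are the
products of the $E_i$ which they contain. Thus $(A,B)$ is determined by the set
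$\{i : E_i \subset A\}$.
\end{proof}

We say that a quasi-isometry $f \colon X_1 \times X_2 \to X'_1 \times X'_2$
\emph{respects the splittings at infinity} if there are bijections
$\Phi_s \colon C(X_s) \to C(X'_s)$ such that
\[
f_\omega(v_1,o) = (\Phi_1(v_1),o), \qquad f_\omega(o,v_2) = (o,\Phi_2(v_2)).
\]
Then $\bar f$ has the same property. Since $f_\omega$ preserves least upper
bounds, $f_\omega(v_1,v_2)$ is equivalent to $(\Phi_1(v_1),\Phi_2(v_2))$.
Supports are unions of equivalence classes. Therefore
\begin{equation} \label{eq:product}
f_\omega(E_1 \times E_2) = \Phi_1(E_1) \times \Phi_2(E_2)
\quad \text{whenever $E_1 \times E_2$ is a support.}
\end{equation}


\section{From infinity to bounded distance} \label{sect:bounded}

The goal of this section is to show that a quasi-isometry which respects two
splittings at infinity is uniformly close to a product map.

Let $Y$ be admissible of rank $k \ge 1$. A \emph{$K$-chart} for $Y$ is a
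$K$-bi-Lipschitz embedding $\phi \colon \R^k \to \CT Y$ with $\phi(0) = o$. For
$p \in Y$, the map $\can_p \circ \phi$ is $K$-Lipschitz and sends $t$ to a point
at distance at least $|t|/K$ from $p$. So the cycle
\[
S_{\phi,p} := (\can_p \circ \phi)_\#\bb{\R^k}
\]
satisfies $\Theta_{p,r}(S_{\phi,p}) \le C(k,K)$ for all $r > 0$. Its class
$[\phi] \in \cZ Y$ does not depend on $p$. By~(K1), this class contains
minimizers, and they are controlled with a constant depending only on $Y$ and
$K$. If $k \ge 2$, then $[\phi]$ corresponds under~(K2) to $\phi_\#\bb{\R^k}$,
and so $\im\phi$ is a support. An oriented $k$-flat $F$ defines a $1$-chart, and
$F$ is a minimizer in the class of this chart.

By iterating the product of a current with an interval \cite[Section 2.3]{Wen},
one defines $\bb{Q} \times V$ for a cube $Q \subset \R^l$ and an integral current
$V$, and by exhaustion $\bb{\R^l} \times M$ for a cycle $M$. The usual boundary
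formula holds. The mass measure of $\bb{Q} \times V$ is at most a dimensional
constant times the product of Lebesgue measure on $Q$ with $\|V\|$. Its slices
under the projection to $\R^l$ are, up to sign, the copies $\{t\} \times V$.

\begin{lemma}[product cycles] \label{lem:cycles}
Let $X = X_1 \times X_2$ with admissible factors of ranks $n_1,n_2$. Let $\psi$
and $\phi$ be $K$-charts for $X_1$ and $X_2$, and let $M \in [\phi]$ be a
minimizer. For $p_1 \in X_1$ put
\[
T := \bigl( (\can_{p_1} \circ \psi) \times \id \bigr)_\#
\bigl( \bb{\R^{n_1}} \times M \bigr).
\]
There is $C = C(X_1,X_2,K)$ such that the following holds.
\begin{enumerate}
\item $T \in [\psi \times \phi]$, $\spt T \subset X_1 \times \spt M$, and
$\Theta_{p,r}(T) \le C$ for all $p \in \{p_1\} \times X_2$ and $r > C$.
\item If $\psi$ is the chart of an $n_1$-flat $F \ni p_1$, then $T$ is
$C$-controlled and $\spt T = F \times \spt M$.
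\end{enumerate}
\end{lemma}

\begin{proof}
Put $g := (\can_{p_1} \circ \psi) \times \id$, and let $p = (p_1,p_2)$. The map
$g$ is $K$-Lipschitz, and $g^{-1}(B_p(r)) \subset B_0(Kr) \times B_{p_2}(r)$.
This gives the density bound, and the assertion on the support is clear. Next,
\[
T - S_{\psi\times\phi,p}
= g_\#\bigl( \bb{\R^{n_1}} \times (M - S_{\phi,p_2}) \bigr).
\]
For large $r$ there is a current $V$ of mass $o(r^{n_2+1})$ such that
$\partial V$ agrees with $M - S_{\phi,p_2}$ near $B_{p_2}(r)$. Let
$Q := [-2Kr,2Kr]^{n_1}$. The current $g_\#(\bb{Q} \times V)$ has mass
$o(r^{n_1+n_2+1})$. Up to sign, its boundary agrees with
$T - S_{\psi\times\phi,p}$ near $B_p(r)$. This proves~(1).

In case~(2), $g$ is an isometric embedding. The support is $F \times \spt M$,
and the density bound holds at all centers. Let $B$ be a ball for which
$T \on B$ is integral, and let $T'$ be a compactly supported integral current
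with the same boundary. Let $\pi \colon X \to F \cong \R^{n_1}$ be the nearest
point projection of the first coordinate. For $t \in F$, put
$B_t := \{y : (t,y) \in B\}$. For almost every $t$, the slice
$\langle T',\pi,t\rangle$ projects to an integral current in $X_2$ whose boundary
is $\pm\partial(M \on B_t)$. As $M$ is minimizing, this slice has mass at least
$\|M\|(B_t)$. The slicing inequality \cite[Theorem 5.6]{AmbK} now gives
\[
\M(T \on B) \le c \int_F \|M\|(B_t)\,dt \le c'\,\M(T')
\]
with dimensional constants $c,c'$.
\end{proof}

In the next two results, $X = X_1 \times X_2$ and $X' = X'_1 \times X'_2$ are
products of admissible spaces without Euclidean factor, and $f \colon X \to X'$
is an $(L,a)$-quasi-isometry that respects the splittings at infinity. The maps
$\Phi_s$ are $L$-bi-Lipschitz and fix $o$. It follows from~(A1) that $X_s$ and
$X'_s$ have the same rank $n_s$. We put $n := n_1 + n_2 \ge 2$. If $\psi,\phi$
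are charts for $X_1,X_2$, then $\im\psi \times \im\phi$ is a support. In
particular, the image of every chart lies in the core, and $\Phi_s$ takes
$K$-charts to $LK$-charts.

\begin{proposition}[mapping slabs] \label{prop:slabs}
Let $\phi$ and $\phi'$ be $K$-charts for $X_2$ and $X'_2$ with
$\Phi_2(\im\phi) = \im\phi'$. Let $M \in [\phi]$ and $M' \in [\phi']$ be
minimizers. Then
\[
f(X_1 \times \spt M) \subset X'_1 \times N_b(\spt M'),
\]
where $b$ depends only on the four factors and on $L,a,K$.
\end{proposition}

\begin{proof}
All bounds in this proof depend only on the data listed. Every point of $X_1$ is
at bounded distance from an $n_1$-flat. So it suffices to consider a point
$x \in F \times \spt M$, where $F \subset X_1$ is an $n_1$-flat. Let $\psi$ be
its chart, and put $\psi' := \Phi_1 \circ \psi$.

By Lemma~\ref{lem:cycles}, $F \times \spt M$ is the support of a controlled cycle
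in $[\psi \times \phi]$. By~(K3) there is a controlled cycle
$S' \in \cZ f\,[\psi \times \phi]$ and a point $x' = (x'_1,x'_2) \in \spt S'$ at
bounded distance from $f(x)$. Let $\Sigma' \in \bZ_n(\CT X')$ correspond to
$[S']$. By~\eqref{eq:supports} and~\eqref{eq:product},
\[
\spt\Sigma' = f_\omega(\im\psi \times \im\phi) = \im(\psi' \times \phi').
\]
The constancy theorem in $\R^n$ shows that
$\Sigma' = \mu\,(\psi' \times \phi')_\#\bb{\R^n}$ for an integer $\mu$. By the
mass bound in~(K2), $|\mu|$ is bounded. Thus $[S'] = \mu\,[\psi' \times \phi']$.

Now let $T'$ be the cycle given by Lemma~\ref{lem:cycles} for $\psi',\phi',M'$
and the base point $x'_1$. Then $\mu T' \sim S'$, and $\Theta_{x',r}(\mu T')$ is
bounded for all $r$ above a bounded threshold. By Lemma~\ref{lem:morse}, $x'$ is
at bounded distance from $\spt T' \subset X'_1 \times \spt M'$.
\end{proof}

\begin{theorem}[product maps] \label{thm:bounded}
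The map $f$ is $D$-close to a product of quasi-isometries $X_s \to X'_s$,
$s = 1,2$. The constant $D$ and the constants of these maps depend only on the
four factors and on $L,a$.
\end{theorem}

\begin{proof}
Let $x = (x_1,x_2) \in X$ and $z := \pr'_2(f(x))$. Choose flats
$F^j \subset X'_2$ for $z$ as in Lemma~\ref{lem:isolate}, with charts $\phi^j$.
Let $M^j$ be a minimizer in $X_2$ in the class of the $L$-chart
$\Phi_2^{-1} \circ \phi^j$.

The point $f(x)$ lies within distance $R_0$ of $X'_1 \times F^j$.
Proposition~\ref{prop:slabs} for $\bar f$ thus shows that $x_2$ is at bounded
distance from $\spt M^j$. The same proposition for $f$ then shows that
\[
f(X_1 \times \{x_2\}) \subset X'_1 \times N_R(F^j)
\]
for all $j$, with $R$ bounded in terms of the data. Hence $\pr'_2 \circ f$ maps
$X_1 \times \{x_2\}$ into $B_z(\varrho(R))$.

By symmetry, $\pr'_1 \circ f$ maps each fiber $\{x_1\} \times X_2$ to a set of
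bounded diameter. So $f$ is at bounded distance from a product map, and the two
factors of this map are necessarily quasi-isometries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:virtual}]
By Proposition~\ref{prop:finite}, the stabilizer in $\QI(X)$ of the
factorization defined by $Y_1 \times Y_2$ has finite index. Its elements respect
the splitting at infinity, so Theorem~\ref{thm:bounded} applies.
\end{proof}


\section{Invariant coarse products} \label{sect:splitting}

This section contains the proof of Theorem~\ref{thm:splitting}. It does not use
Sections~\ref{subsect:cycles}--\ref{sect:bounded}. Fix a point $p \in X$. The
letter $C$ denotes constants depending only on the data of the theorem.

\subsection{Two invariant graphs}
For $s = 1,2$ put
\[
\delta_s(x,y) := \sup_{h \in H} d(f_s(hx),f_s(hy)).
\]
This is an $H$-invariant pseudometric on $X$. By~\eqref{eq:fibers} it lies
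between $d(f_s(x),f_s(y))$ and $L\,d(f_s(x),f_s(y)) + a$. For a large constant
$A$, let $G_s$ be the graph with vertex set $X$ in which $x,y$ are adjacent if
$\delta_s(x,y) \le A$. Let $\rho_s$ be the graph metric on the vertices. Then $H$
acts isometrically on $G_s$, and $A\rho_s \ge \delta_s$.

Conversely, given $x,y$, choose $z \in X$ whose image is at bounded distance from
$(f_1(y),f_2(x))$. Then $z$ is adjacent to $y$ in $G_1$, and subdividing the
segment from $x$ to $z$ into unit steps shows that
$\rho_1(x,y) \le C\,d(f_1(x),f_1(y)) + C$. The same holds for $\rho_2$.

So $G_1$ and $G_2$ are connected and unbounded, and the diagonal map
$X \to G_1 \times G_2$ is an equivariant quasi-isometry. We write
$(b,c) \mapsto [b,c] \in X$ for a quasi-inverse. Then
\[
d(h[b,c],[hb,hc]) \le C \quad \text{for all $h \in H$.}
\]
The product of two unbounded connected graphs has at least quadratic growth,
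so $X \ne \R$.

Choose $C_0$ such that $\rho_1(b,b') > C_0$ implies $d([b,p],[b',p]) > 1$. Let
$P$ be a maximal set of vertices of $G_1$ with mutual distances greater than
$C_0$. As $X$ is proper and cocompact, the number of points of $P$ in a
$\rho_1$-ball is bounded in terms of the radius. Put
\[
P(b,N) := \{b' \in P : \rho_1(b,b') \le N\}, \qquad V(N) := |P(p,N)|.
\]
For every $r \ge 0$ there is a constant $C_r$ such that
\begin{equation} \label{eq:count}
|P(b,N+r)| \le C_r\,V(N) \quad \text{for all $b$ and all $N \ge C_0$.}
\end{equation}
Indeed, choose $h \in H$ with $\rho_1(hb,p) \le C$. Following a shortest path
towards $p$, we see that every point of $hP(b,N+r)$ is within distance
$r + C + 2C_0$ of $P(p,N)$. Only boundedly many points of $hP$ are that close to
a given point, and \eqref{eq:count} follows.

The function $V$ grows at least linearly. Hence there are infinitely many $N$ of
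the form $4^i$ with $V(N) \ge 2V(N/4)$. From now on $N \to \infty$ through these
values. The annulus $P_N := P(p,N) \sm P(p,N/4)$ then satisfies
\begin{equation} \label{eq:annulus}
|P_N| \ge V(N)/2.
\end{equation}

\subsection{Paths of maximal stretch}
For an integer $M \ge 1$ put
\[
D(M) := \sup\{d([b,c],[b,c']) : b \in G_1,\ \rho_2(c,c') \le M\}.
\]
The function $D$ is finite and subadditive, and it grows at least linearly.
So $D(M)/M$ converges to a number $\lambda > 0$, and $D(M) \ge \lambda M$ for all
$M$. Put
\[
E(M) := 1 + \max\{D(M) - \lambda M,\ D(2M) - 2\lambda M\}.
\]
Then $E(M) = o(M)$. If $M/N$ tends to infinity slowly enough, we therefore have
$M E(M) = o(N^2)$. So we can choose $M = M(N)$ and $\eta = \eta(N)$ such that,
with $E := E(M)$,
\begin{equation} \label{eq:scales}
N = o(M), \qquad E = o(\eta), \qquad M\eta = o(N^2).
\end{equation}

Fix $N$ for the moment, and let $J$ be a very large even integer. There are a
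vertex $b \in G_1$ and vertices $c_0,\dots,c_J \in G_2$ with
$\rho_2(c_{j-1},c_j) \le M$ such that
\[
d([b,c_0],[b,c_J]) \ge \lambda JM - 1.
\]
For $b' \in G_1$ and $0 < j < J$, define the defect
\[
e_j(b') := D(2M) - d([b',c_{j-1}],[b',c_{j+1}]) \ge 0.
\]
Suppose that $\rho_1(b,b') \le 2N$. Then
$d([b',c_0],[b',c_J]) \ge \lambda JM - CN$. Summing separately over odd and even
$j$, we get
\[
\sum_{j=1}^{J-1} d([b',c_{j-1}],[b',c_{j+1}])
\ge 2(\lambda JM - CN) - 2D(M).
\]
If $J$ is large enough, it follows that the average of $e_j(b')$ over $j$ is at
most $E$, for all such $b'$.

Let $\nu_r$ be the uniform probability measure on $P(b,N+r)$, and let $\nu$ be
the sum of the unit mass at $b$ and $\sum_{r=0}^N 2^{-r}\nu_r$. The total mass of
$\nu$ is at most $3$, so there is an index $j$ with $\int e_j\,d\nu \le 3E$. Fix
this index, and call $b'$ \emph{bad} if $e_j(b') > \eta$. The bad points have
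$\nu$-measure at most $3E/\eta$, which tends to $0$. Hence $b$ is not bad for
large $N$, and by~\eqref{eq:count}, for each fixed $r$,
\begin{equation} \label{eq:bad}
|\{b' \in P(b,N+r) : b' \text{ is bad}\}| = o(V(N)).
\end{equation}
Put $q := [b,c_j]$ and $q^\pm := [b,c_{j\pm1}]$, and define the convex function
\[
\varphi(x) := d(x,q^-) + d(x,q^+).
\]
All of these objects depend on $N$.

\begin{lemma}[almost parallel] \label{lem:parallel}
We have $d(q,q^\pm) \to \infty$. If $\rho_1(b,b') \le 2N$ and $b'$ is not bad,
then
\[
\varphi([b',c_j]) \le \varphi(q) + o(N),
\]
where the error term is uniform in $b'$.
\end{lemma}

\begin{proof}
Put $y := [b',c_j]$, $y^\pm := [b',c_{j\pm1}]$, and $\ell := \lambda M$. For
large $N$,
\[
d(y^-,y^+) \ge 2\ell - \eta, \qquad d(y,y^\pm) \le \ell + \eta.
\]
The same inequalities hold for $q,q^\pm$, and they give the first assertion.
Furthermore, $d(y^\pm,q^\pm) \le CN$.

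Let $z$ be the midpoint of $y^-$ and $y^+$. The $\CAT(0)$ inequality
and~\eqref{eq:scales} give
\[
d(y,z)^2 \le (\ell+\eta)^2 - (\ell - \eta/2)^2 = o(N^2).
\]
The $\CAT(0)$ inequality also gives
\[
d(z,q^\pm)^2 \le \tfrac12 d(y^-,q^\pm)^2 + \tfrac12 d(y^+,q^\pm)^2
- \tfrac14 d(y^-,y^+)^2.
\]
In the quadrilateral $y^-,y^+,q^+,q^-$, the sum of the squares of the diagonals
is at most the sum of the squares of the sides. Adding the last inequality for
the two signs, we therefore obtain
\[
d(z,q^-)^2 + d(z,q^+)^2
\le \tfrac12 d(q^-,q^+)^2 + d(y^-,q^-)^2 + d(y^+,q^+)^2.
\]
Thus $\varphi(z)^2 \le d(q^-,q^+)^2 + CN^2$. As $d(q^-,q^+) \ge \lambda M$, it
follows that
\[
\varphi(z) \le d(q^-,q^+) + CN^2/M \le \varphi(q) + o(N).
\]
Finally, $\varphi(y) \le \varphi(z) + 2\,d(y,z)$.
\end{proof}

\subsection{An orbit at infinity}
Choose $g = g_N \in H$ with $d(gq,p) \le C$, and put
\[
\varphi_N(x) := \varphi(g^{-1}x) - \varphi(g^{-1}p).
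\]
After passing to a subsequence, $gq^\pm \to \xi^\pm \in \di X$. Then $\varphi_N$
converges locally uniformly to the sum $\beta$ of the Busemann functions of
$\xi^-$ and $\xi^+$, normalized at $p$.

Fix $h \in H$. For $u \in P_N$, choose $b'(u) \in P$ at $\rho_1$-distance at most
$C_0$ from $g^{-1}hu$. The number of preimages of a point under $u \mapsto b'(u)$
is bounded. Since $\rho_1(gb,p) \le C$ and $\rho_2(gc_j,p) \le C$, there is a
constant $r$, depending on $h$ but not on $N$, such that
\[
b'(u) \in P(b,N+r), \qquad d\bigl( g^{-1}h[u,p],[b'(u),c_j] \bigr) \le r.
\]
By~\eqref{eq:annulus} and~\eqref{eq:bad}, the proportion of $u \in P_N$ for which
$b'(u)$ is bad tends to $0$. For all other $u$, Lemma~\ref{lem:parallel} gives
$\varphi_N(h[u,p]) \le o(N)$.

Let $H_0$ be a countable subset of $H$ that is dense for locally uniform
convergence. By a diagonal choice we find $u_N \in P_N$ such that the points
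$x_N := [u_N,p]$ satisfy
\[
\varphi_N(hx_N) \le o(N) \quad \text{for every $h \in H_0$.}
\]
As $u_N \in P_N$, we also have $d(p,hx_N) \ge N/C$ for large $N$. Pass to a
subsequence such that $x_N \to \zeta \in \di X$. The function $\varphi_N$ is
convex and vanishes at $p$. At distance $t$ from $p$ on the segment from $p$ to
$hx_N$, its value is thus at most $t \cdot o(1)$. In the limit, $\beta \le 0$ on
the ray from $p$ to $h\zeta$. By continuity this holds for all $h \in H$.

A convex function that is bounded above on a ray is non-increasing on it. Hence
\emph{$\beta$ is non-increasing along every ray that ends in the orbit $H\zeta$.}

\begin{proof}[End of the proof of Theorem~\ref{thm:splitting}]
Suppose that $X$ is irreducible. For $x \in X$, let $Y_x$ be the closed convex
hull of the rays from $x$ to the points of $H\zeta$. Then $\beta \le \beta(x)$ on
$Y_x$. Neighborhoods of convex sets are convex, so the Hausdorff distance between
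$Y_x$ and $Y_{x'}$ is at most $d(x,x')$. Since $hY_x = Y_{hx}$, the boundary of
$Y_x$ is $H$-invariant. By Lemma~\ref{lem:invariant}, $Y_x = X$.

Thus $\beta$ attains its maximum at every point, so it is constant. It follows
that the rays from any point to $\xi^-$ and $\xi^+$ form a line. So $X$ is a
union of parallel lines and splits off a factor $\R$ \cite[II.2.14]{BriH}. As
$X \ne \R$, this contradicts irreducibility.
\end{proof}


\section{Proofs of the main results}

We first combine Theorems~\ref{thm:virtual} and~\ref{thm:splitting}.

\begin{proposition}[irreducible factors] \label{prop:factors}
Let $X = X_1 \times \dots \times X_k$ be the de Rham decomposition of an
admissible space without Euclidean factor. Let
$f = (f_1,f_2) \colon X \to Y_1 \times Y_2$ be a quasi-isometry to a product of
two admissible spaces without Euclidean factor. Then for every $i$, one of the
maps $f_1,f_2$ sends all $X_i$-fibers to sets of uniformly bounded diameter.
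\end{proposition}

\begin{proof}
The rule $h \mapsto f \circ h \circ \bar f$ defines a homomorphism
$\Isom(X) \to \QI(Y_1 \times Y_2)$, and these quasi-isometries have uniform
constants. By Theorem~\ref{thm:virtual} there is a subgroup
$H \subset \Isom(X)$ of finite index such that, for $h \in H$, the map
$f \circ h \circ \bar f$ is uniformly close to a product $h_1 \times h_2$ of
quasi-isometries. Their constants are uniform, so \eqref{eq:fibers} holds for
$H$. For each $l$, choose a normal subgroup $H_l \subset \Isom(X_l)$ of finite
index that is contained in $H$. It acts cocompactly on $X_l$. By~(A3) it acts
minimally and without a fixed point at infinity.

Write $X = X_i \times W$ and $K := \prod_{l \ne i} H_l$. The group $K$ acts
cocompactly on $W$ and fixes no point of $\di W$. By compactness, some finite
set $T \subset K$ with $1 \in T$ has no common fixed point in $\di W$. Then the
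convex function $w \mapsto \max_{t \in T} d(tw,w)$ has bounded sublevel sets in
$W$. Fix $w_0 \in W$. A subset of $X$ is thus at bounded distance from
$X_i \times \{w_0\}$ if and only if the displacements of all $t \in T$ are
bounded on it.

For $s = 1,2$ put
\[
B_s := \{y \in Y_s : d(t_s(y),y) \le R \text{ for all } t \in T\},
\]
where $R$ is so large that $f(X_i \times \{w_0\}) \subset B_1 \times B_2$. The
displacements of the elements of $T$ are bounded on $\bar f(B_1 \times B_2)$, so
this set lies in a bounded neighborhood of $X_i \times \{w_0\}$. Hence $f$
restricts to a quasi-isometry
\[
X_i \times \{w_0\} \to B_1 \times B_2,
\]
and \eqref{eq:fibers} holds for the group $H_i$. As $X_i$ is irreducible,
Theorem~\ref{thm:splitting} shows that one of the sets $B_s$ is bounded. So $f_s$
is bounded on $X_i \times \{w_0\}$. Applying~\eqref{eq:fibers} to the cocompact
group $K$, we get a uniform bound for the diameters of all sets
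$f_s(X_i \times \{w\})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derham}]
The two spaces have the same rank $n$. If $n = 1$, then both are irreducible and
Gromov hyperbolic. By minimality, such a space equals $\R$ if and only if its
boundary has two points, and there is nothing more to prove. For $n \ge 2$,
Proposition~\ref{prop:descent} reduces the theorem to the case $m = m' = 0$.

We claim that for each $i$ there is an index $\sigma(i)$ such that, for all
$j \ne \sigma(i)$, the map $\pr'_j \circ f$ sends the $X_i$-fibers to sets of
uniformly bounded diameter. This is trivial if $l = 1$. Otherwise choose
$\sigma(i)$ such that $\pr'_{\sigma(i)} \circ f$ is unbounded on an $X_i$-fiber,
and apply Proposition~\ref{prop:factors} to the splitting of $X'$ into
$X'_{\sigma(i)}$ and the product of the other factors.

Up to a bounded error, $\pr'_j \circ f$ therefore depends only on the coordinates
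$x_i$ with $\sigma(i) = j$. As $X'_j$ is unbounded, $\sigma$ is surjective, and
so $k \ge l$. By symmetry $k = l$, and $\sigma$ is a bijection. After
renumbering, $f$ is at finite distance from a product of quasi-isometries
$X_i \to X'_i$.

It remains to make this distance uniform, and we may assume that $k \ge 2$. We
now know that $f_\omega$ is a product map. So for each $i$, the map $f$ respects
at infinity the splittings $X_i \times \prod_{j \ne i} X_j$ and
$X'_i \times \prod_{j \ne i} X'_j$. Theorem~\ref{thm:bounded} gives the required
constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
We begin with the second assertion. Write $f = (f_1,f_2)$ and
$[x,y] := \bar f(f_1(x),f_2(y))$. The map
\[
X \times X \to X \times X, \qquad (x,y) \mapsto ([x,y],[y,x]),
\]
is a quasi-isometry with constants depending only on $L,a$. Indeed, it is
conjugate to the isometry of $(Y_1 \times Y_2)^2$ that exchanges the two copies
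of $Y_2$. We apply Theorem~\ref{thm:derham} to it. In what follows,
$\approx$ means equality up to an error bounded in terms of $X,L,a$.

For each $i$, we find that $\pr_i([x,y])$ depends, up to such an error, on a
single coordinate $x_j$ or $y_j$. Since $[x,x] \approx x$ and $X_i$ is unbounded,
$j = i$, and $\pr_i([x,y]) \approx x_i$ for all $x,y$ or
$\pr_i([x,y]) \approx y_i$ for all $x,y$. Let $I$ and $J$ be the sets of indices
of the first and second kind. Then $[x,y] \approx (x_I,y_J)$. For a fixed point
$p \in X$ it follows that
\[
f_1(x) \approx f_1([x,p]) \approx f_1(x_I,p_J), \qquad
f_2(x) \approx f_2([p,x]) \approx f_2(p_I,x_J).
\]
So $f$ is uniformly close to a product of maps $X_I \to Y_1$ and $X_J \to Y_2$,
and these are quasi-isometries.

As for the first assertion, a reducible admissible space is a product of two
unbounded spaces. Conversely, let $X$ be quasi-isometric to such a product. Then
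$X \ne \R$, by the growth argument in Section~\ref{sect:splitting}. If $X$ has a
Euclidean factor, it is thus reducible. If it has none, then both $I$ and $J$
are non-empty.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
An infinite $\CAT(0)$ group $\Gamma$ acts geometrically on an admissible space
$X$, so the first assertion follows from Theorem~\ref{thm:derham}. In the
situation of the second assertion, $X$ is reducible by
Theorem~\ref{thm:products}. A subgroup of finite index in $\Gamma$ then preserves
both factors of a splitting $X = Z_1 \times Z_2$. This follows from~(A2) if $X$
is not Euclidean, and from Bieberbach's theorem if it is. The subgroup acts with
finite kernel, and its image in $\Isom(Z_1) \times \Isom(Z_2)$ is discrete and
cocompact.
\end{proof}


\end{document}
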